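\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}
\title{On higher order representation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the functions on $G^{k+1}$ that are invariant under a finite group $G$ and have large octahedral norm. For $k=1$ the classical answer is given by representations of bounded dimension. We prove that for every $k$ it is given by homomorphisms from $G$ to compact Lie $k$-groups, taken from a finite list that does not depend on $G$. This yields an inverse theorem and a symmetry preserving regularity lemma for Cayley hypergraphs of all finite groups. We also compute the resulting higher order dual groups in two families. For alternating groups they are dual to the stable homotopy groups of spheres, and for $SL_n(\mathbb F_q)$ they are dual to the $K$-groups of $\mathbb F_q$. The proofs go through a structure theorem on ultra product groups.
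\end{abstract}

\tableofcontents

\section{Introduction}

Higher order Fourier analysis began with Gowers's proof of Szemer\'edi's theorem \cite{Gow1}. On finite abelian groups the qualitative inverse theory of the Gowers norms is now well understood \cite{GTZ,TZ,Sz1,CGS}. In Szegedy's approach the subject grows out of the problem of regularizing a hypergraph that has an abelian group of symmetries \cite{Sz2}, and the answer is phrased in terms of morphisms into compact nilspaces \cite{Sz1}. He also suggested in \cite{Sz2} that non-commutative groups should have a higher order representation theory. This paper has three aims.

\medskip
\noindent 1.) {\it An inverse theorem and a regularity lemma, of every order, for Cayley hypergraphs of arbitrary finite groups.}

\noindent 2.) {\it An algebraic description of the structured part, in which higher Lie groups take the place of nilspaces.}

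\noindent 3.) {\it The computation of higher order dual groups by homotopy theory.}
\medskip

Let $G$ be a finite group. A function $f$ on $G^{k+1}$ is {\bf invariant} if $f(gx_0,\dots,gx_k)=f(x_0,\dots,x_k)$ for all $g\in G$. Invariant subsets of $G^{k+1}$ are the Cayley hypergraphs of $G$. Every vertex transitive hypergraph lifts to one on its automorphism group. Quasirandomness is measured by the octahedral norm \cite{Gow2},
$$\|f\|_\square^{2^{k+1}}=\E_{x^0,x^1\in G^{k+1}}\prod_{v\in\{0,1\}^{k+1}}\mathcal C^{|v|}f(x_0^{v_0},\dots,x_k^{v_k}),$$
where $\mathcal C$ is complex conjugation. Write $x_{\hat\jmath}$ for $x$ with its $j$-th coordinate deleted. If $|f|\le1$, then
\begin{equation}\label{cut}
\|f\|_\square^{2^{k+1}}\le\sup_{|a_j|\le 1}\Bigl|\E_x f(x)\prod_{j=0}^k a_j(x_{\hat\jmath})\Bigr|\le\|f\|_\square .
\end{equation}
The functions $a_j$ here ignore the symmetry of $f$. Let $\|f\|_\inv$ be the same supremum taken over {\it invariant} $a_j$. Our subject is the gap between $\|f\|_\inv$ and $\|f\|_\square$.

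For $k=1$ this gap is explained by representation theory. If $f(x_0,x_1)=F(x_0^{-1}x_1)$, then $\|f\|_\inv=|\E F|$, while
\begin{equation}\label{pw}
\|f\|_\square^4=\sum_{\pi\in\hat G}\dim\pi\cdot{\rm tr}\bigl((\hat F(\pi)^*\hat F(\pi))^2\bigr).
\end{equation}
Thus $\|f\|_\square$ is large exactly when $F$ correlates with a matrix coefficient of a homomorphism into a unitary group of bounded dimension (compare \cite{Gow3}).

For larger $k$ there are new examples. Put $dc(x)=\sum_j(-1)^jc(x_{\hat\jmath})$. If $c:G^{k+1}\to\T=\mathbb R/\mathbb Z$ is invariant and $dc=0$, then $e^{2\pi ic}$ has norm one. More generally, $dc$ may be prescribed by structure of lower order. The next definitions describe all systems of such equations.

We write $[m]$ for $\{0,\dots,m\}$ and for the full simplex on this set. In all our simplicial complexes the vertices of each simplex are ordered, compatibly with its faces. Lie groups may be disconnected or finite. A map is {\bf tame} if it is Borel and almost every point is a point of continuity.

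\begin{definition}[Compact Lie $k$-groups]
A compact Lie $1$-group is a compact Lie group $K$. A labelling of a complex $L$ by it is a map $y$ from the vertices of $L$ to $K$.

For $k\ge2$, a compact Lie $k$-group $\cK$ consists of a compact Lie $(k-1)$-group $\cK'$, a compact abelian Lie group $A_k$ on which $K$ acts continuously by automorphisms, and a tame $(k+1)$-cocycle $\kappa_k$ on $\cK'$ with values in $A_k$. A labelling of $L$ by $\cK$ is a labelling $t$ by $\cK'$ together with an $A_k$-valued function $c_k$ on the $k$-simplices of $L$, such that
$$dc_k(\pi)=\kappa_k(t|_\pi)\qquad\text{for every $(k+1)$-simplex $\pi$ of $L$.}$$
\end{definition}

The terms in this recursive definition have the following meaning. Let $\cK(L)$ be the set of labellings $(y,c_2,\dots,c_k)$. The group $K$ acts on it diagonally. On a simplex the values of $c_j$ on the faces containing $0$ are arbitrary, and they determine the other values. This gives coordinates
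\begin{equation}\label{coord}
\cK([m])\cong K^{m+1}\times\prod_{j=2}^kA_j^{\binom mj},
\end{equation}
from which $\cK([m])$ takes its topology and its Haar measure. An {\bf $m$-cochain} on $\cK$ with values in a $K$-module $A$ is an equivariant Borel map $u:\cK([m])\to A$. We put $du(t)=\sum_j(-1)^ju(t|_{[m+1]\setminus j})$. A {\bf cocycle} satisfies $du=0$ everywhere.

This is the usual description of a homotopy $k$-type by Postnikov invariants \cite{May}, with compact Lie groups in place of discrete ones. For example $\kappa_2(y)=\lfloor\{y_1-y_0\}+\{y_2-y_1\}\rfloor(y_3-y_2)$ defines a compact Lie $2$-group with $K=A_2=\T$.

\begin{definition}[Homomorphisms]
A homomorphism $\phi:G\to\cK$ consists of a group homomorphism $\rho:G\to K$ and maps $c_j:G^{j+1}\to A_j$, $2\le j\le k$, such that
$$c_j(gx)=\rho(g)\,c_j(x)\qquad\text{and}\qquad dc_j=\kappa_j(\rho,c_2,\dots,c_{j-1})$$
hold everywhere. It assigns a labelling $\phi(x)\in\cK([m])$ to every $x\in G^{m+1}$. For $\chi\in\hat A_k$ we define the invariant function $\chi_\phi(x)=\chi(\rho(x_0)^{-1}c_k(x))$.
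\end{definition}

Arbitrary invariant functions of at most $k$ variables are also structured, and we record them by colours. A {\bf coloured} $k$-group $\cK^+$ is a compact Lie $k$-group together with nonempty finite sets $N_1,\dots,N_k$. A labelling by $\cK^+$ is a labelling by $\cK$ together with an arbitrary colour from $N_j$ on each $j$-simplex, $1\le j\le k$. In the Haar measure the colours are uniform and independent of everything else.

A {\bf colouring} $\xi$ of $G$ is a system of invariant maps $\xi_j:G^{j+1}\to N_j$. Fix metrics for the weak convergence of measures on the spaces $\cK^+([m])$. The pair $(\phi,\xi)$ is {\bf $b$-balanced} if, for all $m\le1/b$, the law of $(\phi,\xi)(x)$ for random $x\in G^{m+1}$ is within $b$ of Haar measure. We use the same term when there are no colours.

A {\bf model} $M$ of order $k$ is a coloured $k$-group with $|N_k|=1$, together with a continuous $K$-invariant function $\Psi:\cK^+([k])\to\mathbb C$ with $|\Psi|\le1$.

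\begin{theorem}[Regularization]\label{reg}
Let $k\ge1$ and $\epsilon>0$, and let $F$ be any positive function on models of order $k$. There is a finite list of models with the following property. For every finite group $G$ and every invariant $f:G^{k+1}\to\mathbb C$ with $|f|\le1$, there are a model $M$ on the list and a decomposition $f=f_s+f_e+f_r$ into invariant functions such that
\begin{enumerate}
\item $f_s=\Psi(\phi,\xi)$, where $\phi:G\to\cK$ is a homomorphism, $\xi$ is a colouring, and $(\phi,\xi)$ is $F(M)$-balanced;
\item $\|f_e\|_2\le\epsilon$;
\item $\|f_r\|_\square\le F(M)$.
\end{enumerate}
\end{theorem}

Balance makes the decomposition suitable for counting, since the density in $f_s$ of a hypergraph on $m+1$ vertices is then close to an integral over $\cK^+([m])$. In the corresponding inverse theorem a single function $\chi_\phi$ closes the gap between the two norms.

\begin{theorem}[General inverse theorem]\label{inverse}
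Let $k\ge2$. Consider triples $(\cK,\chi,\eta)$, where $\cK$ is a compact Lie $k$-group, $\chi\in\hat A_k$ and $\eta>0$. For every $\delta>0$ and every positive function $F$ on triples there is a finite list of triples with the following property. If $G$ is a finite group and $f:G^{k+1}\to\mathbb C$ is invariant with $|f|\le1$ and $\|f\|_\square\ge\delta$, then
\begin{equation}\label{corr}
\|f\chi_\phi\|_\inv\ge\eta
\end{equation}
for some triple on the list and some $F(\cK,\chi,\eta)$-balanced homomorphism $\phi:G\to\cK$.

Conversely, for every triple there is $b>0$ such that, if $\phi$ is $b$-balanced and $f$ is invariant with $|f|\le1$, then (\ref{corr}) implies $\|f\|_\square\ge b$.
\end{theorem}

In special families of groups one can say which $k$-groups occur. We call a sequence of groups {\bf quasirandom} if the groups are nontrivial and the least dimension of a nontrivial representation tends to infinity.

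\begin{theorem}[Specialized inverse theorem]\label{plus}
Let $k\ge2$ and let $G_1,G_2,\dots$ be a quasirandom sequence of finite groups. Let $B$ be a simply connected CW complex whose homotopy groups $\pi_j$ are finite. Suppose that there are maps $BG_i\to B$ inducing isomorphisms on integral homology in degrees at most $k+1$. Then there are a $k$-group $\cK$ with $K=1$ and $A_j=\pi_j$, and homomorphisms $\phi_i:G_i\to\cK$, with the following properties.
\begin{enumerate}
\item Uniformly over invariant $f:G_i^{k+1}\to\mathbb C$ with $|f|\le1$,
$$\|f\|_\square^{2^{k+1}}\le Q\max_{\chi\in\hat\pi_k}\|f\chi_{\phi_i}\|_\inv+o_{i\to\infty}(1),\qquad Q=\prod_{j=2}^k|\pi_j|^{\binom kj}.$$
\item If $\chi\ne1$, then $\|\chi_{\phi_i}\|_\inv\to0$ and $\liminf\|\chi_{\phi_i}\|_\square>0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{stems}
Fix $k\ge2$ and consider the following assertion about a sequence of groups $G_n$: for invariant $f_n:G_n^{k+1}\to\mathbb C$ with $|f_n|\le1$, if $\|f_n\|_\inv\to0$ then $\|f_n\|_\square\to0$.

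For the alternating groups it holds if and only if the $k$-th stable homotopy group of spheres is zero. For $SL_n(\mathbb F_q)$ with $q$ fixed it holds if and only if $k$ is even.
\end{corollary}

For example, in the range $2\le k\le13$ the assertion holds for alternating groups exactly when $k$ is $4$, $5$ or $12$ \cite{Toda}.

As in \cite{Sz1}, all these results are deduced from one theorem on ultra product groups, Theorem \ref{main}. For this reason we obtain no effective bounds on the finite lists, or on the $o(1)$ term.

\subsection{Relation to earlier work}

The case $k=1$ of Theorem \ref{reg} is essentially the Peter--Weyl theorem. A symmetry preserving regularity lemma for graphs is in \cite{Sz3}.

If $G$ is abelian, invariant functions are functions on $G^k$, and $\|\cdot\|_\square$ is the directional Gowers norm along the $k$ axes and the diagonal. Austin \cite{Aus} studied the extremal and near extremal cases of the inverse problem for directional norms, and found the role of group cohomology in it. Mili\'cevi\'c \cite{Mil} proved an inverse theorem for another family of directional norms. The case $k=2$, $G=\mathbb F_p^n$ of the present problem was settled recently; see \cite{B1,B2}. We know of no published inverse theorem for these norms on general finite groups with $k\ge2$.

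The non-commutative Gowers norms of \cite{Sz4} concern functions of one variable and form a different generalization. We do not rederive the nilsequence description of the classical Gowers norms.

The measure theory below is that of Elek and Szegedy \cite{ESz}, and the overall scheme follows \cite{Sz1}. Towers of abelian extensions go back to Host and Kra \cite{HK}. Our proof that the fibres are abelian is a measurable Eckmann--Hilton argument. Its discrete relatives are the polygroupoids of Goodrick, Kim and Kolesnikov \cite{GKK}. Lemma \ref{stab} ends with the averaging argument of \cite{Kaz}. It is related to the regularization of measurable cocycles in \cite{AM} and to cosystolic expansion \cite{EK}.

\section{Compact Lie $k$-groups and their cocycles}

In this section $\cK^+$ is a coloured $k$-group.

\subsection{Random cones}

A labelling $t\in\cK^+([m])$ extends to $[m+1]$ by choosing the additional coordinates in (\ref{coord}) and the additional colours. If these are chosen independently and uniformly, we call the result a {\bf random cone} over $t$.

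\begin{lemma}\label{cone}
Restriction to a face is tame and measure preserving. The restriction of a random cone to a face containing the new vertex is a random cone. The average of a bounded tame function over the random cone is a tame function of $t$.
\end{lemma}

\begin{proof}
If $0\notin\pi$, then $c_j(\pi)$ is $\kappa_j(t|_{0\cup\pi})$ plus a signed sum of coordinates. This gives tameness of restriction.

Haar measure can be sampled level by level. At level $j$ one takes any solution of $dc_j=\kappa_j$ and adds $d\eta$, where $\eta$ is a uniform random $(j-1)$-cochain on the simplex. A random cone is sampled in the same way, starting from a solution that extends the given one and using only those $\eta$ that vanish on $[m]$. Indeed, a cocycle $c$ vanishing on $[m]$ is the coboundary of $\pi\mapsto c(0\cup\pi)$, taken to be zero when $0\in\pi$, and this cochain vanishes on $[m]$. Both descriptions pass to faces.

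The last statement follows from Fubini's theorem and dominated convergence.
\end{proof}

\subsection{Labellings of a prism}

For a finite ordered set $\tau$ let $P(\tau)$ be the following triangulation of the prism over $\tau$. It has the vertices of $\tau$ and a new vertex $b_\alpha$ for each nonempty $\alpha\subseteq\tau$. Its simplices are the sets
$$\alpha_0\cup\{b_{\alpha_1},\dots,b_{\alpha_r}\},\qquad\alpha_0\subseteq\alpha_1\subsetneq\dots\subsetneq\alpha_r,$$
ordered as listed. Those with $r=0$ form $\tau$. Those with $\alpha_0=\emptyset$ form the barycentric subdivision $\sd(\tau)$.

These three complexes are cones. By the method of acyclic models there are chain maps $S:C_*(\tau)\to C_*(\sd(\tau))$ and $R:C_*(P(\tau))\to C_*(\tau)$, and maps $H,T$ of degree one with values in $C_*(P(\tau))$, such that
\begin{equation}\label{homot}
\partial H+H\partial=1-S\ \text{ on }C_*(\tau),\qquad\partial T+T\partial=1-R\ \text{ on }C_*(P(\tau)).
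\end{equation}
We may take $R=1$ and $T=0$ on $C_*(\tau)$. All four maps commute with order preserving injections. They are constructed by induction on dimension, each simplex being treated inside the smallest $P(\alpha)$ that contains it.

A {\bf parameter} $\lambda_\alpha$ for a face $\alpha$ consists of an element $g_\alpha\in K$ and of data on the simplices $\pi$ of $P(\alpha)$ that contain $b_\alpha$. These data are a colour for $\pi$, if its dimension calls for one, and an element $a_\pi\in A_j$ if $\dim\pi=j-1$ with $2\le j\le k$. The space of parameters depends only on $|\alpha|$ and has a uniform measure.

Given $t=(y,c_2,\dots,c_k,\text{colours})\in\cK^+(\tau)$ and parameters for all faces, we extend $t$ to a labelling $t^P$ of $P(\tau)$. New simplices take their colours from the parameters, and $y(b_\alpha)=y(\min\alpha)g_\alpha$. Let $\eta_j(\pi)=y(\min\alpha)\,a_\pi$ if $b_\alpha$ is the last vertex of $\pi$, and let $\eta_j=0$ on $\tau$. For $j=2,\dots,k$ in turn, put
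\begin{equation}\label{ext}
c_j^P=c_j\circ R+\kappa_j\circ T+d\eta_j.
\end{equation}
Here $\kappa_j$ is evaluated on the levels already extended, so it is a cocycle on $P(\tau)$. By (\ref{homot}),
$$dc_j^P=\kappa_j\circ R+\kappa_j\circ(1-R)=\kappa_j .$$
Thus $t^P$ is a labelling that extends $t$.

The construction is $K$-equivariant. The restriction of $t^P$ to $P(\alpha)$ depends only on $t|_\alpha$ and on the parameters of the faces of $\alpha$. The colours of $t$ affect nothing outside $\tau$. Comparing (\ref{ext}) with the proof of Lemma \ref{cone} gives the next statement.

\begin{lemma}\label{prism}
Let $\pi=\pi'\cup\{b_\alpha\}$ be a simplex with last vertex $b_\alpha$. Fix $t$ and the parameters of the proper faces of $\alpha$. These determine $t^P|_{\pi'}$. If $\lambda_\alpha$ is uniformly random, then $t^P|_\pi$ is a random cone over $t^P|_{\pi'}$. For $\pi'=\emptyset$ this means that $y(b_\alpha)$ is Haar distributed.
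\end{lemma}

\subsection{Stability of the cocycle equation}

Let $A$ be a compact abelian Lie group. We always use a translation invariant metric on $A$ that is given near $0$ by a Euclidean norm on the Lie algebra. We write $|a|$ for the distance from $0$, and $\|u\|_1=\E|u|$. All our actions on $A$ factor through finite groups, and we choose the metric so that they are isometric.

The next lemma replaces an approximate solution by an exact one and removes the colours at the same time. Its constants do not depend on $\cK^+$.

\begin{lemma}[Stability]\label{stab}
For $m\ge1$ there are $C,\epsilon_0>0$, depending only on $m$ and the metric group $A$, with the following property. Let $z$ be a tame $(m+1)$-cocycle on $\cK$ and let $u$ be a tame $m$-cochain on $\cK^+$, both with values in $A$. Suppose that $\|du-z\|_1\le\epsilon$, where $0<\epsilon\le\epsilon_0$. Then there are a tame $m$-cochain $u'$ on $\cK$ and an $(m-1)$-cochain $h$ on $\cK^+$ such that
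$$du'=z\ \text{ everywhere},\qquad\|u-u'-dh\|_1\le C\epsilon .$$
\end{lemma}

\begin{proof}
Put $e=du-z$ and $p_{m+1}=|e|$. For $0\le j\le m$ let $p_j(t)$ be the average of $p_{j+1}$ over a random cone over $t\in\cK^+([j])$. These functions are tame and invariant, and each has mean at most $\epsilon$.

Let $N$ be the number of simplices of $\sd([m+1])$. Put $\theta_{-1}=\epsilon$, and choose $\theta_j\in[2N\theta_{j-1},4N\theta_{j-1}]$ so that $\{p_j=\theta_j\}$ is a null set. Call a labelled $j$-simplex {\it good} if $p_j<\theta_j$ on it.

\medskip\noindent{\it Choice of parameters.}
By induction on $|\alpha|\le m+2$ we choose $\lambda_\alpha$ so that all simplices of $\sd(\alpha)$ are good. It will be a $K$-invariant Borel function of the uncoloured part of $t|_\alpha$, given by the same rule for all faces of the same size.

Suppose this has been done for the proper faces of $\alpha$. By Lemma \ref{prism} and Markov's inequality, a uniform parameter makes a given simplex of $\sd(\alpha)$ bad with probability at most $1/(2N)$. So, for every $t$, the successful parameters have measure at least $1/2$. Success does not depend on the colours of $t$.

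For each size $r\le m+2$ take an infinite list of candidate parameters, all independent and uniform. Let $\lambda_\alpha$ be the first successful candidate on the list for the size $|\alpha|$. If there is none, use a Borel choice of a successful parameter. Such a choice exists on the slice $y(\min\alpha)=1$, because a Borel set whose sections have positive measure has a Borel uniformization \cite[18.7]{Kec}. We extend it by invariance.

Let both $t$ and the lists be random. Given $t$ and the lists for smaller sizes, the law of $\lambda_\alpha$ has density at most $2$. Lemma \ref{prism} and induction show that for every simplex $\pi$ of $P([m+1])$ the law of $t^P|_\pi$ is at most $2^{m+2}$ times Haar measure. The labellings produced by any one candidate also have absolutely continuous laws.

Consequently, for almost all lists and almost all $t$, the following statements hold.
\begin{itemize}
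\item Every face has a successful candidate.
\item Every labelled simplex that is examined or produced is a continuity point of the relevant functions among $\kappa_j,p_j,u,z,e$.
\item The equality $p_j=\theta_j$ never occurs.
\end{itemize}
By (\ref{ext}) and induction on $|\alpha|$, the chosen parameters are constant near such a $t$, and $t^P$ is continuous at $t$. Hence $u(t^P|_\pi)$, $z(t^P|_\pi)$ and $e(t^P|_\pi)$ are tame functions of $t$.

For a cochain $w$, write $wS(t)$ and $wH(t)$ for the values of $w$ on the chains $S(\tau)$ and $H(\tau)$, labelled by $t^P$. The density bound gives $\E\|eH\|_1=O_m(\epsilon)$. We fix lists for which $\|eH\|_1=O_m(\epsilon)$ and the tameness statement holds.

\medskip\noindent{\it Correction.}
Put $u_0=uS+zH$ and $h=uH$. Then $u_0$ is tame and does not depend on the colours. Since our choices are compatible with faces, (\ref{homot}) and $dz=0$ give
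$$du_0=z+eS,\qquad u-u_0-dh=eH .$$
All simplices of the subdivision are good, so the cocycle $eS$ satisfies $|eS|=O_m(\epsilon)$ {\it everywhere}. If $\epsilon_0$ is small, then $eS=\exp w$ for a tame cochain $w$ of size $O_m(\epsilon)$ with values in the Lie algebra. We have $dw=0$, because $dw$ is small and $\exp dw=0$.

For $t\in\cK([m])$ let $w'(t)$ be $(-1)^{m+1}$ times the average of $w$ over a random cone over $t$. Averaging the equation $dw=0$ over a random cone and using Lemma \ref{cone}, we get $dw'=w$. The cochain $u'=u_0-\exp w'$ has the required properties.
\end{proof}

A finite group $G$ is a compact Lie $1$-group, and its cochains are the usual homogeneous cochains. Applying the lemma without colours and taking $u'+dh$, we obtain the following.

\begin{corollary}\label{finstab}
Let $z$ be an $(m+1)$-cocycle and $u$ an $m$-cochain on a finite group, with $\|du-z\|_1\le\epsilon$ and $0<\epsilon\le\epsilon_0$. Then $du''=z$ for some $u''$ with $\|u-u''\|_1\le C\epsilon$. In particular a cocycle with $\|z\|_1\le\epsilon_0$ is a coboundary.
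\end{corollary}

\section{Ultra product groups and their factors}

\subsection{Invariant $\sigma$-algebras}

Let $\omega$ be a countably incomplete ultra filter on some index set. Let $\bG=\prod_\omega G_i$ be an ultra product of finite groups with $\lim_\omega|G_i|=\infty$. Statements about $G_i$ are meant for $\omega$-almost all $i$.

For a finite set $V$ the space $\bG^V$ carries the Loeb measure. We use its standard properties (see \cite{ESz}). Fubini's theorem holds, and every measurable map to a compact metric space agrees almost everywhere with an ultra limit. All $\sigma$-algebras are taken modulo null sets.

For $J\subseteq V$ let $\cP_J$ be the $\sigma$-algebra of sets depending only on $x_J$. Let $\cA_J\subseteq\cP_J$ consist of the invariant sets. By Fubini's theorem, a function that is almost invariant under each $g\in\bG$ equals its average over $\bG$ almost everywhere. Put
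$$\cP_V^n=\bigvee_{|J|\le n}\cP_J,\qquad\cA_V^n=\bigvee_{|J|\le n}\cA_J .$$
For a set $\sigma$ of size $n+1$ we define
$$\cF_\sigma=\cA_\sigma\cap\cP_\sigma^n,\qquad\cL_\sigma=\cA_\sigma^n\subseteq\cF_\sigma .$$
We write $\cF_n$ and $\cL_n$ when $\sigma=[n]$.

Since $\cP_\sigma^n$ is preserved by $\bG$, we have $\E(f|\cP_\sigma^n)=\E(f|\cF_\sigma)$ for invariant $f$. By (\ref{cut}), a bounded invariant function has $\|f\|_\square=0$ if and only if $\E(f|\cF_\sigma)=0$. Our task is therefore to describe $\cF_n$ over $\cL_n$.

\begin{lemma}[Independence]\label{indep}
Let $\tau\subset\sigma\subseteq V$ with $|\tau|=n\ge1$ and $|\sigma|=n+1$, and let $f\in L^\infty(\cA_\sigma)$.
\begin{enumerate}
\item[(a)] $\E(f|\bigvee_{J\not\supseteq\sigma}\cP_J)=\E(f|\cF_\sigma)$.
\item[(b)] $\E(f|\cA_\tau\vee\bigvee_{J\not\supseteq\tau}\cA_J)=\E(f|\cL_\sigma)$.
\item[(c)] $\E(f|\cL_\sigma\vee\cP_\sigma^{n-1})=\E(f|\cL_\sigma)$.
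\item[(d)] If $V=\sigma\cup\{w\}$ with $w\notin\sigma$, then $\cF_\sigma\subseteq\bigvee_{v\in\sigma}\cF_{V\setminus v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a)--(c) we may assume that the right hand side is zero, and we must show that $f$ is orthogonal to products of generators. For (a), fix the variables outside $\sigma$.

For (b), write $\sigma=\tau\cup\{v\}$. The integrand is invariant, so we may put $x_v=1$. Fix the variables outside $\sigma$. A factor from $\cA_J$ with $J\not\supseteq\tau$ becomes a function $a(x_{J'})$ with $J'\subsetneq\tau$. This is the value at $x_v=1$ of the $\cL_\sigma$-measurable function $a(x_v^{-1}x_{J'})$. Hence the integral is zero.

For (c), add a new variable $x_w$ and substitute $x_w^{-1}x$ for $x$. Invariant factors do not change, and a factor from $\cP_J$ with $|J|\le n-1$ becomes $\cA_{J\cup w}$-measurable. Now use (b).

For (d), let $f$ be $\cF_\sigma$-measurable. The identity $f(x)=f(x_w^{-1}x)$ shows that $f$ is an $L^2$ limit of sums of products $\prod_{v\in\sigma}f_v$ with $f_v\in L^\infty(\cA_{V\setminus v})$. Projection to $\cP_V^n$ fixes $f$. By (a) it sends such a product to $\prod_v\E(f_v|\cF_{V\setminus v})$.
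\end{proof}

By (b), the algebras $\cA_\sigma$, where $\sigma$ runs over the $(n+1)$-sets containing a fixed vertex, are conditionally independent over $\cA_V^n$.

\begin{lemma}\label{noise}
Let $n\ge1$ and let $g$ be an $\cA_{[n]}$-measurable map to a standard Borel space. There is an $\cA_{[n]}$-measurable variable $\xi$, uniform on $[0,1]$ and independent of $\cF_n$, such that $g$ is measurable with respect to $\xi$ and $\cF_n$.
\end{lemma}

\begin{proof}
We may assume that $g=\lim_\omega g_i$ takes values in $[0,1]$. Let $\eta_i$ assign independent uniform elements of $\T$ to the orbits of $G_i$ on $G_i^{n+1}$. The $2^{n+1}$ tuples in the definition of $\|\cdot\|_\square$ lie in distinct orbits with probability $1-O_n(1/|G_i|)$. So, for integers $r\ge0$ and $s\neq0$,
$$\E\,\bigl\|g_i^r\exp(2\pi\sqrt{-1}\,s\eta_i)\bigr\|_\square^{2^{n+1}}=O_n(1/|G_i|).$$
Sum this with weights $2^{-r-|s|}$, and fix $\eta_i$ for which the sum is at most its mean. Then all these norms vanish in the limit. Hence $\eta=\lim_\omega\eta_i$ is uniform and independent of $g$ and $\cF_n$ together.

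Regard $\eta$ as $[0,1)$-valued, and let $\Phi$ be the conditional distribution function of $g$ given $\cF_n$. Then $\xi=(1-\eta)\Phi(g-)+\eta\Phi(g)$ is conditionally uniform, and $g$ is the conditional $\xi$-quantile.
\end{proof}

A {\bf noise} of order $n$ is an ultra limit $\xi=(\xi_1,\dots,\xi_n)$ of colourings in which each $\xi_j$ is uniform on a finite set $N_j$ and independent of $\cF_j$.

\subsection{Higher order characters and strong homomorphisms}

A {\bf finite quotient} of $\bG$ is an ultra limit of homomorphisms from the $G_i$ to a fixed finite group. Let $\bG$ act on a compact abelian Lie group $A$ through a finite quotient. For an equivariant measurable map $c:\bG^{n+1}\to A$ we write $\tilde c(x)=x_0^{-1}\cdot c(x)$. This function is invariant.

\begin{definition}
Let $n\ge2$. We call $c$ an {\bf $n$-th order character} if $\widetilde{dc}$ is $\cA^n_{[n+1]}$-measurable. It is {\bf nondegenerate} if $\tilde c$ is Haar distributed and independent of $\cL_n$.
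\end{definition}

\begin{lemma}\label{dich}
Let $c$ be an $n$-th order character. Then $\tilde c$ is $\cF_n$-measurable. For every $\chi\in\hat A$, either $\chi(\tilde c)$ is $\cL_n$-measurable or $\E(\chi(\tilde c)|\cL_n)=0$.
\end{lemma}

\begin{proof}
We have $c(x)=dc(w,x)+\sum_j(-1)^jc(w,x_{\hat\jmath})$. For a typical fixed $w$ the right hand side is $\cP^n_{[n]}$-measurable. This proves the first claim.

For the second, work on $V=[n+1]$ and put
$$u_j=\chi(x_0^{-1}\cdot c(x_{\hat\jmath})),\qquad m_j=|\E(u_j|\cA_V^n)| .$$
Any $n+1$ of the $u_j$ are conditionally independent over $\cA_V^n$, and their alternating product is $\cA_V^n$-measurable. Thus $m_j=\prod_{l\ne j}m_l$ for every $j$. At almost every point the $m_j$ are therefore all $0$ or all $1$.

For $j\ge1$ we have $m_j=m(x_{\hat\jmath})$, where $m=|\E(\chi(\tilde c)|\cL_n)|$. The equations $m_j=m_{j+1}$ for $1\le j\le n$ show that $m$ depends only on $x_0$. Since $m$ is invariant, it is constant.
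\end{proof}

Let $\phi_i:G_i\to\cK$ be homomorphisms into a fixed compact Lie $n$-group, and let $\phi=(\rho,c_2,\dots,c_n)$ be their ultra limit. We define $\phi(x)\in\cK([m])$ as the ultra limit in the coordinates (\ref{coord}).

We call $\phi$ a {\bf strong homomorphism} if $\rho$ is Haar distributed and each $\tilde c_j$ is $\cF_j$-measurable, Haar distributed and independent of $\cL_j$. A finite quotient $\gamma=\lim_\omega\gamma_i$ {\bf factors through} $\phi$ if $\gamma_i=p\circ\rho_i$ for a fixed continuous homomorphism $p$ on $K$.

\begin{lemma}\label{haar}
If $\phi$ is strong and $\xi$ is a noise, then $(\phi,\xi)(x)$ is Haar distributed on $\cK^+([m])$ for every $m$.
\end{lemma}

\begin{proof}
The variable $\rho(x_0)$ is independent of $\cA_{[m]}$, so it is enough to consider the invariant coordinates. The variables $\rho(x_0^{-1}x_v)$, $v\ne0$, are independent and Haar distributed. Reveal them first. Then reveal the values of $\xi_1,\tilde c_2,\xi_2,\dots$ in this order, taking $\tilde c_j$ only on faces that contain $0$.

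Everything revealed before $\tilde c_j$ is $\cA^j_{[m]}$-measurable, and everything revealed before $\xi_j$ is $\cP^j_{[m]}$-measurable. By parts (b) and (a) of Lemma \ref{indep} respectively, each new value is uniform and independent of the earlier ones.
\end{proof}

Whenever these laws are Haar, we have $u(\phi,\xi)=\lim_\omega u(\phi_i,\xi_i)$ almost everywhere for every tame $u$. This is the reason for requiring tameness. In particular $(\phi,\xi)$ commutes with restriction to faces, and $dc_j=\kappa_j(\phi)$, almost everywhere.

\section{The main theorem}

\begin{theorem}[Main theorem]\label{main}
Let $n\ge1$, let $f_1,\dots,f_r\in L^\infty(\cA_{[n]})$, let $\gamma$ be a finite quotient of $\bG$, and let $\epsilon>0$. There are a compact Lie $n$-group $\cK$, a strong homomorphism $\phi:\bG\to\cK$ through which $\gamma$ factors, and a noise $\xi$ of order $n$, such that
$$\|f_l-\Psi_l(\phi,\xi)\|_2<\epsilon\qquad(1\le l\le r)$$
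for some continuous $K$-invariant functions $\Psi_l$ on $\cK^+([n])$.
\end{theorem}

Projection to $\cF_n$ averages out $\xi_n$ and fixes the other invariant coordinates. After retracting the values to the unit disc we obtain the version used in the applications.

\begin{corollary}\label{main2}
If $f$ is $\cF_k$-measurable and $|f|\le1$, then $f$ is an $L^2$ limit of functions $\Psi(\phi,\xi)$, where $\Psi$ belongs to a model of order $k$, $\phi$ is strong and $\xi$ is a noise.
\end{corollary}

\subsection{Outline of the proof}

The case $n=1$ is representation theory. For $n\ge2$ we use induction.

\medskip\noindent{\bf Step 1. (Abelian fibres)} We pass to a separable subsystem and show that the fibres of $\cF_n$ over $\cL_n$ are torsors of compact abelian groups.

\medskip\noindent{\bf Step 2. (Global characters)} We identify the fibre groups with one another. The monodromy of this identification factors through finite quotients. The result is the following.

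\begin{proposition}\label{generate}
Let $n\ge2$ and let $\cB\subseteq\cF_n$ be separable. There are nondegenerate $n$-th order characters $c^1,c^2,\dots$ such that each $\tilde c^{\,r}$ is a function of $\tilde c^{\,r+1}$, and $\cB$ lies in the $\sigma$-algebra generated by $\cL_n$ and the $\tilde c^{\,r}$.
\end{proposition}

\noindent{\bf Step 3. (Exact characters)} By induction the coboundary of a character is close to a function on a coloured $(n-1)$-group. Lemma \ref{stab} turns this function into the next Postnikov invariant. Corollary \ref{finstab} then gives exact homomorphisms on the finite groups.

\subsection{A separable subsystem}

Fix $n\ge2$ and a separable $\cB\subseteq\cF_n$. We call $(n+1)$-sets of vertices {\bf cells} and $n$-sets {\bf walls}. Unions are written by juxtaposition.

We choose two variables with values in standard Borel spaces: an $\cA_{[n-1]}$-measurable variable $s$ and an $\cF_n$-measurable variable $z$. Each will generate a $\sigma$-algebra that is invariant under permutations of the coordinates. Thus every cell $\sigma$ has a variable $z_\sigma$, and reordering $\sigma$ only changes the way it is parametrized. Let $s_V$ be the collection of the values of $s$ on the walls contained in $V$. We require that $\cB$ lies in the $\sigma$-algebra generated by $z$, and that the following hold.
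\begin{enumerate}
\item[(S1)] The conditional law $\mu_\sigma$ of $z_\sigma$ given $\cL_\sigma$ is a function of $s_\sigma$.
\item[(S2)] For $w\notin\sigma$, the conditional law of $s_{\sigma w}$ given $\cA_\sigma$ is a function of $s_\sigma$.
\item[(S3)] In a set of $n+2$ vertices, the variable of each cell is a function of the variables of the other cells.
\end{enumerate}

Such a choice is possible. By Lemma \ref{indep}(b), projection to $\cA_\sigma$ sends $\cA^n_{\sigma w}$-measurable functions to $\cL_\sigma$-measurable ones. Also, a separable subalgebra of a join lies in a join of separable subalgebras. Together with Lemma \ref{indep}(d), this shows that the demands made by (S1)--(S3) on a given separable pair of $\sigma$-algebras can be met in a larger separable pair. We symmetrize, repeat countably many times, and take the join.

Two consequences will be used. The first follows from Lemma \ref{indep}(b) and (S1).
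\begin{enumerate}
\item[(F)] Suppose that, in a family of cells of $V$, the cell $\sigma$ has a {\it free wall}, meaning a wall contained in no other member. Given $s_V$ and the variables of the other members, $z_\sigma$ has law $\mu_\sigma$. In particular, the variables of cells with a common vertex are independent given $s_V$. The same holds with $\cA_V^n$ in place of $s_V$.
\item[(I)] For distinct $w,w'\notin\sigma$, the variables $s_{\sigma w}$ and $s_{\sigma w'}$ are independent given $s_\sigma$.
\end{enumerate}
For (I), note that these variables are independent given $\cP_\sigma$. Their conditional laws are invariant, so by (S2) they are functions of $s_\sigma$.

Let $Z_\sigma$ be the range of $z$ with the measure $\mu_\sigma$. A {\bf move} replaces a vertex $v$ of a cell $\sigma=\tau v$ by a new vertex $w$, giving $\sigma'=\tau w$. The other $n$ cells of $\tau vw$ are its {\bf side cells}.

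Fix $s_{\sigma w}$ and the variables of the side cells. By (F), $z_\sigma$ and $z_{\sigma'}$ have the laws $\mu_\sigma$ and $\mu_{\sigma'}$. By (S3) each determines the other. So the move defines an isomorphism of probability spaces
$$\beta:Z_\sigma\to Z_{\sigma'},\qquad\beta(z_\sigma)=z_{\sigma'},$$
which depends measurably on $s_{\sigma w}$ and on the side variables.

\subsection{Abelian fibres}

A random isomorphism $\beta$ between standard probability spaces is {\bf spreading} if $z$ and $\beta(z)$ are independent for an independent random point $z$. Equivalently, the mean of its Koopman operator $U_\beta$ is the expectation operator. A closed subgroup of $\Aut(Z)$ is spreading if it carries a spreading probability measure.

\begin{lemma}\label{commute}
Let $R$ and $R'$ be commuting spreading subgroups of $\Aut(Z)$. Then $R$ is compact, and $Z$ can be identified with $R$ so that $R$ acts by left translations. Moreover $R'$ is the group of all right translations, which is the centralizer of $R$.
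\end{lemma}

\begin{proof}
Let $\nu$ be a spreading measure on $R'$. For bounded $g$, the operator $T_g=\int g(r)U_r\,d\nu(r)$ satisfies $|T_gf|\le\|g\|_\infty\E|f|$. So it has a bounded kernel and is compact. These operators commute with $R$, and their common kernel is zero. The finite dimensional eigenspaces of the operators $T_g^*T_g$ therefore span $L^2(Z)$, and $R$ is compact.

Both groups are ergodic. An ergodic action of a compact group is homogeneous, so $Z=R/L$, and the centralizer of $R$ is $N(L)/L$ acting on the right. Since $R'$ is ergodic, $N(L)=R$. Since $R$ acts faithfully, $L=1$. Finally, a closed ergodic group of right translations contains all of them.
\end{proof}

\begin{lemma}\label{abelian}
For almost every value of $s_\sigma$, the space $Z_\sigma$ is a torsor of a compact abelian group $A_\sigma\le\Aut(Z_\sigma)$. Almost surely a move conjugates $A_\sigma$ onto $A_{\sigma'}$, by an isomorphism that depends only on $s_{\sigma w}$.
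\end{lemma}

\begin{proof}
Consider a move $\beta$ at the vertex $v$ of $\sigma$. Obtain $\tilde\beta$ by resampling all side variables independently, keeping $s_{\sigma w}$ fixed. Let $R_v\le\Aut(Z_\sigma)$ be the closed group generated by the support of the law of $\tilde\beta^{-1}\beta$ given $s_\sigma$. For $u\in\sigma\setminus v$, define $R_{v,u}$ in the same way, but resample only the side cell that omits $u$. Inserting a third, fully independent copy of $\beta$ shows that $R_{v,u}\subseteq R_v$.

All cells of $\sigma w$ except the one omitting $u$ have the common vertex $u$. By (F), $\beta$ is spreading even when only that one side variable is random. Hence $R_{v,u}$ and $R_v$ are spreading.

We claim that $R_v$ commutes with $R_{u,v}$. Write $\sigma=Juv$, take new vertices $w,w'$, and condition on $s_V$ for $V=Juvww'$. Consider the square of moves
$$Juv\xrightarrow{\ \beta_1\ }Juw\xrightarrow{\ \alpha_2\ }Jw'w,\qquad Juv\xrightarrow{\ \alpha_1\ }Jw'v\xrightarrow{\ \beta_2\ }Jw'w .$$
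The only side cells that contain $J$ are $Jvw$, which belongs to $\beta_1$ and $\beta_2$, and $Juw'$, which belongs to $\alpha_1$ and $\alpha_2$.

In the family consisting of $\sigma$ and all the side cells, $Juw'$ has the free wall $Jw'$. After its removal, $\sigma$ has the free wall $Ju$. So $z_\sigma$, $z_{Juw'}$ and the collection of the remaining side variables are independent. Both composite moves send $z_\sigma$ to $z_{Jw'w}$. Therefore, almost surely,
\begin{equation}\label{square}
\alpha_2\beta_1=\beta_2\alpha_1 .
\end{equation}
This remains true if $z_{Juw'}$ is resampled. Denoting the resampled maps by $\tilde\alpha_1,\tilde\alpha_2$, we get
\begin{equation}\label{conj}
\beta_1^{-1}(\tilde\alpha_2^{-1}\alpha_2)\beta_1=\tilde\alpha_1^{-1}\alpha_1 .
\end{equation}

Among the side cells of $\beta_1,\alpha_1,\alpha_2$, the cell $Jvw$ has the free wall $Jw$, and all the others contain $u$. So their variables are independent. Also $\beta_1$ shares no side cell with $\alpha_1$ or $\alpha_2$. Hence (\ref{conj}) still holds when $\beta_1$ is replaced by a fully resampled copy $\tilde\beta_1$. It follows that $\tilde\beta_1^{-1}\beta_1$ commutes with $\tilde\alpha_1^{-1}\alpha_1$.

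Given $s_V$, these two random automorphisms are independent, and their laws depend only on $s_{\sigma w}$ and $s_{\sigma w'}$ respectively. By (I) they are independent given $s_\sigma$. So their supports commute, and the claim is proved.

By Lemma \ref{commute}, all the groups $R_v$ and $R_{u,v}$ are compact and simply transitive, and $R_{u,v}$ is the centralizer of $R_v$. The inclusion $R_{u,v}\subseteq R_u$ is then an equality. Thus $R_u$ is the centralizer of $R_v$ whenever $u\ne v$. Since $\sigma$ has at least three vertices, the groups $R_v$ are all equal and abelian. This group is $A_\sigma$.

For the last statement, fix $s_{\sigma w}$ and a typical $\tilde\beta$. The random element $a=\tilde\beta^{-1}\beta$ of $A_\sigma$ is spreading, so it is Haar distributed. The reverse move shows that $\tilde\beta a\tilde\beta^{-1}=\beta\tilde\beta^{-1}$ lies in $A_{\sigma'}$. Hence $\tilde\beta A_\sigma\tilde\beta^{-1}\subseteq A_{\sigma'}$, with equality because both groups are simply transitive. Since $A_\sigma$ is abelian, $\beta=\tilde\beta a$ induces the same isomorphism as $\tilde\beta$.
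\end{proof}

\subsection{Global characters}

\begin{proof}[Proof of Proposition \ref{generate}]
For $x\in\bG^{n+1}$ let $D_x$ be the countable dual of the group in Lemma \ref{abelian}. We identify it with the set of joint eigenlines in the $L^2$ space of the fibre. Being an eigenline of almost every $\tilde\beta^{-1}\beta$ is a Borel condition. By the Lusin--Novikov theorem \cite[18.10]{Kec}, the lines can be enumerated measurably in $s_\sigma$.

Choose measurably a typical base point in each fibre. For $\lambda\in D_x$ let $e_\lambda$ be the function in the line $\lambda$ that equals $1$ at the base point. Then $\lambda\mapsto e_\lambda$ is multiplicative, and the $e_\lambda$ form an orthonormal basis.

\medskip\noindent{\it Trivializing the duals.}
By Lemma \ref{abelian}, replacing one coordinate of $x$ by a random element gives an isomorphism $D_x\to D_{x'}$ that depends only on the values of $s$. By (\ref{square}), replacements in different coordinates commute.

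Two successive replacements $v\to w\to w'$ in the same coordinate have the same effect as the direct replacement $v\to w'$. Indeed, no side cell of these three moves contains the wall $\sigma\setminus v$. So $z_\sigma$ is independent of all their side variables, and the two isomorphisms of probability spaces agree.

Fix a typical $y\in\bG^{n+1}$ and put $D=D_y$. Replacing the coordinates of $y$ one at a time by those of $x$ gives $\iota_x:D\to D_x$. The two relations just proved show that $\iota_{x'}$ is almost surely the composition of $\iota_x$ with the isomorphism $D_x\to D_{x'}$. In terms of our enumeration, $x\mapsto\iota_x$ is measurable in $\cL_n\vee\cP^{n-1}_{[n]}$, since it depends only on values of $s$ on walls formed from $x$ and $y$.

\medskip\noindent{\it Monodromy.}
For $g\in\bG$ we have $D_{gx}=D_x$. The automorphism $\iota_{gx}^{-1}\iota_x$ of $D$ is unchanged when one coordinate of $x$ is resampled. So it is almost everywhere equal to a constant $\gamma(g)$. The map $\gamma:\bG\to\Aut(D)$ is a homomorphism, and it is measurable by Fubini's theorem.

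The stabilizer of an element of $D$ has countably many cosets, all of the same measure. Hence all orbits are finite. So $D$ is an increasing union of finitely generated invariant subgroups $D^r$, and the kernel $N$ of the action on $D^r$ is measurable and of finite index.

This action is through a finite quotient in our sense. Choose an ultra product $E=\prod_\omega E_i$ that agrees with $N$ up to a null set, and let $\nu$ be its measure. The set $E\cap gE$ has measure $\nu$ for $g\in N$ and measure $0$ otherwise. Thus $N$ is the ultra product of the sets $\{g:|E_i\cap gE_i|>\nu|G_i|/2\}$. By \L o\'s's theorem these are normal subgroups with quotient $\bG/N$.

\medskip\noindent{\it The characters.}
Define $c:\bG^{n+1}\to\hat D$ by $\chi(c(x))=e_{\iota_x\chi}(z(x))$ for $\chi\in D$. After a change on a null set, $c$ is equivariant for the dual action, and
$$\chi(\tilde c(x))=e_{\tilde\iota_x\chi}(z(x)),\qquad\tilde\iota_x=\iota_x\gamma(x_0).$$
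The map $\tilde\iota$ is invariant and measurable in $\cL_n\vee\cP_{[n]}^{n-1}$. By Lemma \ref{indep}(c) it is $\cL_n$-measurable. Given $\cL_n$, the functions $\chi(\tilde c)$ are therefore exactly the functions $e_\lambda(z)$. So $\tilde c$ is Haar distributed and independent of $\cL_n$, and together with $\cL_n$ it determines $z$.

It remains to consider $dc$. Put $V=[n+1]$, and let $z_j$ be the variable of the cell $V\setminus j$. Then
$$\chi(\widetilde{dc})=\prod_{j=0}^{n+1}e_{\lambda_j}(z_j)^{(-1)^j},\qquad\lambda_j=\iota_{x_{\hat\jmath}}\gamma(x_0)\chi .$$
Each $\lambda_j$ is $\cA_V^n$-measurable, since it is determined by $\tilde\iota_{x_{\hat\jmath}}$ and $\gamma(x_1^{-1}x_0)$. We condition on $\cA_V^n$.

The ordered cells $V\setminus j$ and $V\setminus(j+1)$ differ by a move in one coordinate, and this move matches $\lambda_j$ with $\lambda_{j+1}$. So $e_{\lambda_j}(z_j)/e_{\lambda_{j+1}}(z_{j+1})$ is a function of the side variables. Hence, for each $j\le n$, the product is a function of $(z_l)_{l\ne j,j+1}$.

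For $j=0$ this says that it is a function of $(z_l)_{l>1}$. Suppose it is a function of $(z_l)_{l>j}$, where $1\le j\le n$. It is also a function of $(z_l)_{l\ne j,j+1}$, and the variables $(z_l)_{l\ne j}$ are independent by (F). So it is a function of $(z_l)_{l>j+1}$. By induction it is constant, which means that $\widetilde{dc}$ is $\cA_V^n$-measurable.

The projections $c^r$ of $c$ to the Lie groups $\widehat{D^r}$ are the required characters.
\end{proof}

\subsection{Exact characters}

\begin{lemma}\label{exact}
For $n\ge2$ and a metric group $A$ as above there are $C,\zeta_0>0$ with the following property. Let $c$ be an $n$-th order character with values in $A$. Let $\phi'=\lim_\omega\phi_i'$ be a strong homomorphism into an $(n-1)$-group $\cK'$, through which the action on $A$ factors, and let $\xi$ be a noise of order $n-1$. Suppose that
$$\|dc-u(\phi',\xi)\|_1<\zeta\le\zeta_0$$
for some $(n+1)$-cochain $u$ on $\cK'^+$.

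Then there are a tame cocycle $\kappa$ on $\cK'$, an $n$-cochain $h$ on $\cK'^+$, and cochains $c_i'$ on $G_i$ with $dc_i'=\kappa(\phi_i')$ everywhere. Their ultra limit $c'$ satisfies
$$\|c-c'-h(\phi',\xi)\|_1\le C\zeta,$$
and $\tilde c-\tilde c'$ is $\cL_n$-measurable.
\end{lemma}

\begin{proof}
By Lemma \ref{haar} we may take $u$ to be tame. To do so, approximate it on the slice $y_0=1$ by a step function whose level sets have null boundary, and extend by equivariance. Since $ddc=0$, the same lemma gives $\|du\|_1\le(n+3)\zeta$.

Lemma \ref{stab} with $z=0$ gives $\kappa$ and $h$ with $\|u-\kappa-dh\|_1=O(\zeta)$. Thus $c''=c-h(\phi',\xi)$ satisfies $\|dc''-\kappa(\phi')\|_1=O(\zeta)$.

Write $c''$ as an ultra limit of equivariant cochains $c''_i$. Since $\kappa$ is tame, $\|dc_i''-\kappa(\phi_i')\|_1=O(\zeta)$. Moreover $\kappa(\phi_i')$ is an exact cocycle on $G_i$. Corollary \ref{finstab} gives $c_i'$ with $dc_i'=\kappa(\phi_i')$ and $\|c_i'-c_i''\|_1=O(\zeta)$.

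Each invariant coordinate of $(\phi',\xi)$ depends on at most $n$ variables. So $\tilde c-\tilde c''$ is $\cL_n$-measurable, and $b=c''-c'$ is an $n$-th order character with $\|b\|_1=O(\zeta)$. If $\zeta_0$ is small, then $\E\chi(\tilde b)\ne0$ for all $\chi$ in a fixed finite generating set of $\hat A$. By Lemma \ref{dich}, $\tilde b$ is $\cL_n$-measurable.
\end{proof}

\subsection{Completing the induction}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=1$. The algebra $\cF_1$ is generated by the functions $\rho(x_0^{-1}x_1)$, where $\rho$ runs over ultra limits of unitary representations of fixed dimension. These functions are clearly $\cF_1$-measurable. Conversely, suppose that a bounded function $\lim_\omega F_i(x_0^{-1}x_1)$ is orthogonal to all their matrix entries. Since $\|\hat F_i(\pi)\|_{op}^2\le\|F_i\|_2^2/\dim\pi$, we get $\max_\pi\|\hat F_i(\pi)\|_{op}\to0$. By (\ref{pw}) and Parseval's identity, its octahedral norm is zero.

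By Lemma \ref{noise}, the $f_l$ can therefore be approximated by functions of one such $\rho(x_0^{-1}x_1)$ and a noise $\xi_1=\lfloor q\xi\rfloor$. Replace $\rho$ by $(\rho,\gamma)$, which takes values in $U(d)\times\Gamma$ with $\Gamma$ finite. Let $K$ be the closure of its image. The law of $\rho$ is invariant under a dense subgroup of $K$, so it is Haar measure.

Each neighbourhood of $K$ contains $\rho_i(G_i)$ for $\omega$-almost all $i$. By the theorem of Montgomery and Zippin \cite{MZ}, a subgroup of a Lie group lying sufficiently close to a compact subgroup $K$ is conjugated into $K$ by an element close to the identity. So we may assume that $\rho_i(G_i)\subseteq K$, without changing $\rho$ or the $\gamma_i$. This settles the case $n=1$.

Now let $n\ge2$. By Lemma \ref{noise} and Proposition \ref{generate}, there are
\begin{itemize}
\item a finite valued, uniform, invariant variable $\xi_n$ that is independent of $\cF_n$,
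\item a nondegenerate $n$-th order character $c$, with values in some $A$,
\item a finite valued $\cA_{[n-1]}$-measurable function $g$,
\end{itemize}
and continuous functions $\Phi_l$ such that
\begin{equation}\label{approx}
\bigl\|f_l-\Phi_l\bigl(\xi_n,\tilde c,(g(x_{\hat\jmath}))_{j=0}^n\bigr)\bigr\|_2<\epsilon/2 .
\end{equation}

Choose $\zeta$ small in terms of $A$, $\epsilon$ and the $\Phi_l$. Since $\widetilde{dc}$ is $\cA^n_{[n+1]}$-measurable, it is within $\zeta/2$ in $\|\cdot\|_1$ of a function of the values of some finite valued $\cA_{[n-1]}$-measurable $g'$ on the walls of $[n+1]$.

Apply the induction hypothesis to the indicators of the level sets of $(g,g')$, and to a finite quotient that includes both $\gamma$ and the action on $A$. If the error is small enough, we obtain $\phi'$ and $\xi'$ satisfying the hypothesis of Lemma \ref{exact}, such that $g$ agrees with a $K$-invariant function of $(\phi',\xi')$ outside a set of measure $\zeta$.

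Let $\kappa,h,c_i'$ be given by Lemma \ref{exact}. Then $\cK=(\cK',A,\kappa)$ is a compact Lie $n$-group, and the $\phi_i=(\phi_i',c_i')$ are homomorphisms into it. Their ultra limit $\phi$ is strong, because $c$ is nondegenerate and $\tilde c-\tilde c'$ is $\cL_n$-measurable.

Put $\xi=(\xi',\xi_n)$. In (\ref{approx}) replace $c$ by $c'+h(\phi',\xi')$, and replace $g$ by its approximation. For small $\zeta$ this puts $f_l$ at distance less than $\epsilon$ from a bounded $K$-invariant Borel function of $(\phi,\xi)$. By Lemma \ref{haar} we may take this function to be continuous.
\end{proof}

\section{Higher order dual groups}

In this section we assume the hypotheses of Theorem \ref{plus}, and $\omega$ is any non-principal ultra filter on $\mathbb N$. By quasirandomness $\cF_1$ is trivial, and so is every finite quotient of $\bG$.

Let $\cK^n$ be the $n$-th Postnikov section of $B$ in its standard simplicial form \cite[\S25]{May}. The complex $\cK^1$ is a point. An $m$-simplex of $\cK^n$ is an $m$-simplex $t$ of $\cK^{n-1}$ together with a $\pi_n$-valued $n$-cochain $c_n$ on $[m]$ satisfying $dc_n=\kappa_n(t)$, where $\kappa_n$ represents the Postnikov invariant. So $\cK^n$ is a finite $n$-group with $K=1$.

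Since $\cK^k$ is a Kan complex, the map $BG_i\to B\to\cK^k$ is represented by a simplicial map. This is a homomorphism $\phi_i=(c_{2,i},\dots,c_{k,i})$. Let $\phi_i^n$ be its truncation to $\cK^n$, and let $\phi^n$ be the ultra limit.

\begin{lemma}\label{rel}
Let $2\le n\le k$ and let $A$ be an abelian group. Suppose that $\kappa$ is an $A$-valued $(n+1)$-cocycle on $\cK^{n-1}$, and that $c$ is an $n$-cochain on $G_i$ with $dc=\kappa(\phi_i^{n-1})$. There is a unique $\alpha\in\Hom(\pi_n,A)$ such that
$$\kappa=\alpha\kappa_n+du,\qquad c=\alpha c_{n,i}+u(\phi_i^{n-1})+dh$$
for some cochains $u$ on $\cK^{n-1}$ and $h$ on $G_i$.
\end{lemma}

\begin{proof}
The pairs $(\kappa,c)$ are the cocycles of the mapping cone that computes $H^{n+1}(\cK^{n-1},BG_i;A)$. The pairs $(du,u(\phi_i^{n-1})+dh)$ are its coboundaries.

The map $BG_i\to\cK^n$ is bijective on homology in degrees at most $n$ and surjective in degree $n+1$. So $H^j(\cK^n,BG_i;A)=0$ for $j\le n+1$. The exact sequence of the triple gives
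$$H^{n+1}(\cK^{n-1},BG_i;A)\cong H^{n+1}(\cK^{n-1},\cK^n;A).$$
By the relative Hurewicz theorem the last group is $\Hom(\pi_n,A)$. By the definition of the Postnikov invariant, $\alpha$ corresponds to $(\alpha\kappa_n,\alpha c_n)$.
\end{proof}

\begin{proposition}\label{universal}
For $1\le n\le k$ the homomorphism $\phi^n$ is strong, and Theorem \ref{main} holds with $\phi=\phi^n$ for all $f_l$ and $\epsilon$.
\end{proposition}

\begin{proof}
For $n=1$ this is Lemma \ref{noise}. Let $n\ge2$, assume the statement for $n-1$, and put $\phi'=\phi^{n-1}$. The ultra limit $c_n$ is an $n$-th order character.

Suppose that $c_n$ is degenerate. By Lemma \ref{dich}, $\alpha c_n$ is $\cL_n$-measurable for some nonzero $\alpha:\pi_n\to\T$. By induction, for any $\zeta>0$ there are a noise $\xi$ and an $n$-cochain $u$ with $\|\alpha c_n-u(\phi',\xi)\|_1<\zeta$. Then $\|du-\alpha\kappa_n\|_1=O(\zeta)$.

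Lemma \ref{stab} gives $u'$ and $h$ with $du'=\alpha\kappa_n$ and $\|u-u'-dh\|_1=O(\zeta)$. Hence
$$\alpha c_{n,i}-u'(\phi_i')-dh(\phi_i',\xi_i)$$
is a cocycle on $G_i$ of norm $O(\zeta)$. For small $\zeta$ it is a coboundary, by Corollary \ref{finstab}. The uniqueness in Lemma \ref{rel}, applied to $(\alpha\kappa_n,\alpha c_{n,i})$, now gives $\alpha=0$. This contradiction shows that $\phi^n$ is strong.

Next let $c$ be any $n$-th order character, with values in $A$. By induction the hypothesis of Lemma \ref{exact} can be met with this $\phi'$. So, modulo an $\cL_n$-measurable function, $c$ is an ultra limit of solutions of $dc_i'=\kappa(\phi_i')$. Apply Lemma \ref{rel} to these solutions. The set $\Hom(\pi_n,A)$ is finite, so $\alpha$ is the same for $\omega$-almost all $i$. Thus $c-\alpha c_n$ is $\cL_n$-measurable.

By Proposition \ref{generate}, $\cF_n$ is generated by $c_n$ and $\cL_n$. Lemma \ref{noise} and the induction hypothesis finish the proof.
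\end{proof}

Define the $n$-th order dual group of $\bG$ as the group of $\T$-valued $n$-th order characters modulo the $\cL_n$-measurable ones. The proof shows that for $2\le n\le k$ it is $\Hom(\pi_n(B),\T)$.

\section{Consequences of the main theorem}

\subsection{Regularization and the inverse theorem}

\begin{proof}[Proof of Theorem \ref{reg}]
Suppose that no finite list works. For each finite set $i$ of models choose a counterexample $(G_i,f_i)$. Let $\omega$ be an ultra filter on these finite sets that contains $\{i:M\in i\}$ for every model $M$. It is countably incomplete. We get a contradiction by finding one model that works for $\omega$-almost all $i$. Put $f=\lim_\omega f_i$.

If $|G_i|$ is bounded along $\omega$, we may assume that $G_i=G$. Take $K=G$, all other data trivial, $\Psi=f$, $f_e=f_i-f$ and $f_r=0$.

Otherwise write $\E(f|\cF_k)=\lim_\omega f_i'$ with $f_i'$ invariant. Corollary \ref{main2} gives a model $M$ with $\|\E(f|\cF_k)-\Psi(\phi,\xi)\|_2<\epsilon$. Put
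$$f_s=\Psi(\phi_i,\xi_i),\qquad f_e=f_i'-f_s,\qquad f_r=f_i-f_i'.$$
Then $\lim_\omega\|f_e\|_2<\epsilon$ and $\lim_\omega\|f_r\|_\square=0$. By Lemma \ref{haar}, the laws of $(\phi_i,\xi_i)$ converge to Haar measure along $\omega$. So $M$ works for $\omega$-almost all $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
Argue in the same way, with finite sets of triples as indices. If $|G_i|$ is bounded along $\omega$, the trivial $k$-group works. Indeed, for $k\ge2$ the indicator of an orbit is a product of invariant functions of at most $k$ variables.

Otherwise $\E(f|\cF_k)\ne0$, so $f$ has nonzero correlation with some $\Psi(\phi,\xi)$ from Corollary \ref{main2}. This function is measurable with respect to $\tilde c_k$ and $\cL_k$. Such functions are spanned by the products $\chi(\tilde c_k)\prod_ja_j(x_{\hat\jmath})$ with $a_j$ invariant and $|a_j|\le1$. One of these products has correlation $2\eta>0$ with $f$ in absolute value. The triple $(\cK,\chi,\eta)$ then works for $\omega$-almost all $i$.

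If the converse fails for some triple, take counterexamples with $b=1/i$ and pass to an ultra product. The orders $|G_i|$ tend to infinity, because $\|\cdot\|_\square$ is a norm on each fixed group. The limit $\phi$ has Haar laws, so $dc_k=\kappa_k(\phi)$ almost everywhere, and $c_k$ is a $k$-th order character. By Lemma \ref{dich}, $\chi_\phi$ is $\cF_k$-measurable. Then (\ref{corr}) contradicts $\E(f|\cF_k)=0$.
\end{proof}

\subsection{Special families of groups}

\begin{proof}[Proof of Theorem \ref{plus}]
Take $\cK=\cK^k$ and the $\phi_i$ of the previous section. It is enough to prove the two assertions in the limit along every non-principal ultra filter.

For $\chi\ne1$, the function $\chi(c_k)$ is nonzero, $\cF_k$-measurable and orthogonal to $\cL_k$, by Proposition \ref{universal}. This proves the second assertion.

For the first, let $f$ be an ultra limit of invariant functions bounded by $1$. By Proposition \ref{universal}, $\E(f|\cF_k)$ is an $L^2$ limit of functions $g=\Psi(\phi,\xi)$ as in Corollary \ref{main2}, with $\phi=\phi^k$ fixed.

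By Lemma \ref{haar}, $\|g\|_\square^{2^{k+1}}$ is an average over $\cK^+([2k+1])$. Let $\sigma$ be the face corresponding to $x^0$. Fix the uncoloured labelling, and the colours on simplices not contained in $\sigma$, so that the modulus of the remaining average is at least $\|g\|_\square^{2^{k+1}}$. Every factor other than the one belonging to $\sigma$ is now a function of the colours on a proper face of $\sigma$.

Let $t_0$ be the uncoloured labelling that we fixed on $\sigma$. The variable $\phi(x)$ is uniform on a set of size $Q$ and independent of the colours. Hence
$$\Bigl|\E\,g(x)\,1_{\phi(x)=t_0}\prod_ja_j(x_{\hat\jmath})\Bigr|\ge\|g\|_\square^{2^{k+1}}/Q$$
for some invariant $a_j$ bounded by $1$.

The conditions on $c_2,\dots,c_{k-1}$ in the indicator can be absorbed into the $a_j$. The condition $c_k=a$ has indicator $\E_{\chi\in\hat\pi_k}\chi(c_k-a)$. So the same bound holds with some $\chi(c_k)$ in place of the indicator. The test function is $\cF_k$-measurable, and $\|f\|_\square=\|\E(f|\cF_k)\|_\square$. Letting $g$ tend to $\E(f|\cF_k)$ proves the first assertion.
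\end{proof}

\begin{proof}[Proof of Corollary \ref{stems}]
Under the hypotheses of Theorem \ref{plus}, the assertion in the corollary holds if and only if $\pi_k(B)=0$.

Both families are quasirandom. They are also homologically stable \cite{RW,vdK}. So for large $n$ the theorem applies with $B$ equal to the plus construction $B\Alt(\infty)^+$ or $BSL(\mathbb F_q)^+$ respectively.

The first space is the universal cover of $BS_\infty^+$. By the Barratt--Priddy--Quillen theorem \cite{BP}, its homotopy groups in degrees at least $2$ are the stable homotopy groups of spheres, which are finite.

The homotopy groups of the second space in degrees $j\ge2$ are the groups $K_j(\mathbb F_q)$. Quillen \cite{Qui} proved that $K_{2r}(\mathbb F_q)=0$ and $K_{2r-1}(\mathbb F_q)\cong\mathbb Z/(q^r-1)$ for $r\ge1$. The latter group is nontrivial for $r\ge2$.
\end{proof}

\end{document}
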